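# A proof of Helleseth's three-valued conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1976 Helleseth conjectured that two $p$-ary m-sequences of period $p^n-1$ never have a three-valued cross-correlation function when $n$ is a power of $2$. This was known for $p=2$ and $p=3$. We prove it for every prime $p$. Consequently, three-valued cross-correlation functions exist if and only if $n$ is not a power of $2$. The result follows from a sharp divisibility theorem for three-weight codes that does not assume cyclicity. We also obtain new restrictions, in every degree $n$, on three-weight cyclic codes whose duals have two zeros.

## 1. Introduction

Throughout, $p$ is a prime, $q=p^n$, $F=\mathbb F_q$, and $v_p$ is the $p$-adic valuation. Let $\psi_F(x)=\exp(2\pi i\,\mathrm{Tr}(x)/p)$ be the canonical additive character of $F$. For a positive integer $d$, put

$$W_F(a,b)=\sum_{x\in F}\psi_F(ax+bx^d),\qquad 
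\mathcal C_d=\bigl\{(\mathrm{Tr}(ax+bx^d))_{x\in F^*}:a,b\in F\bigr\}.$$

The exponent $d$ is *degenerate* over a subfield $K$ if it is congruent to a power of $p$ modulo $|K|-1$.

When $\gcd(d,q-1)=1$, the *spectrum* of $d$ is the set $\{W_F(a,1):a\in F^*\}$. Subtracting $1$ from its elements gives the cross-correlation values of an m-sequence and its $d$-decimation. A degenerate exponent has at most two spectral values, and a nondegenerate one has at least three [6, Theorem 4.1]. We call $d$ *three-valued* if it has exactly three.

Three-valued exponents give three-weight cyclic codes $\mathcal C_d$, and they have been sought since the 1960s. See [1, Table 1] and [7] for the known families, and Ding, Gao and Zhou [4, Section V] for ternary examples.

Write $n=2^sm$ with $m$ odd. If $m>1$ and $e=2^s$, then by work of Gold, Kasami, Trachtenberg and Helleseth (see [1, Table 1]), the exponent

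$$d=2^e+1\quad(p=2),\qquad d=(p^{2e}+1)/2\quad(p\text{ odd})\tag{1}$$

is three-valued, with spectrum $\{0,\pm p^{(n+e)/2}\}$. Helleseth [6, Conjecture 5.2] conjectured that no three-valued exponent exists when $m=1$.

### Previous results

Calderbank, McGuire, Poonen and Rubinstein [2] proved the conjecture for $p=2$ under the assumption that the spectrum has the form $\{0,\pm A\}$. Aubry, Katz and Langevin [1] extended this to all $p$. Feng [5] proved the conjecture for $p=2$ assuming only that $0$ is in the spectrum. Katz then settled $p=2$ by proving the following theorem, which we use.

**Theorem K** (Katz [8, Theorems 1.7 and 1.9]). *If $d$ is three-valued, then $d\equiv1\pmod{p-1}$, and the three values are rational integers, one of which is $0$.*

In [9], Katz showed that the two nonzero values either both have valuation greater than $n/2$, or both have valuation exactly $n/2$. He excluded the second case for $p\le3$, and so proved the conjecture for $p=3$. The conjecture remained open for $p\ge5$; see [10] and Open Problem 1 in the survey of Helleseth and Li [7].

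### New results

**Theorem 1.** *Let $p$ be any prime. If $n$ is a power of $2$, then every nondegenerate exponent coprime to $p^n-1$ has at least four spectral values. Hence $\mathbb F_{p^n}$ admits a three-valued exponent if and only if $n$ is not a power of $2$.*

The main step does not involve power maps. Call a nonempty subset $D$ of an $\mathbb F_p$-vector space $G$ a *cone* if it is closed under multiplication by $\mathbb F_p$. In particular, $0\in D=-D$. For a character $\phi$ of $G$ and an element $g\in G$, put

$$\widehat D(\phi)=\sum_{x\in D}\phi(x),\qquad N(g)=\#\{(x,y)\in D^2:x+y=g\}.$$

**Theorem 2.** *Let $|G|=q^2$, and let $D\subset G$ be a cone of size $q$ that is not a subspace. Suppose that $\widehat D$ takes at most two nonzero values on the nontrivial characters. Then it takes exactly two, they are integers $A>0>B$, and the following hold.*

*(a) $v_p(A)>n/2$ and $v_p(B)>n/2$.*

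*(b) $A\ge |B|$.*

*(c) Let $V$ be the average of $N$ on $D\setminus\{0\}$. If $V\le\sqrt{pq}$, then $V$ is a power of $p$ and $A=-B=\sqrt{Vq}$.*

In coding terms, Theorem 2 applies to every projective $p$-ary code of length $(q-1)/(p-1)$ and dimension $2n$ that has three nonzero weights, one of which is $q/p$. The other two weights are $(q-A)/p$ and $(q-B)/p$.

Part (a) eliminates Katz's exceptional case for all $p$ and $n$. By (1), it is sharp for every $n\geq 3$ not divisible by $4$.

For cyclic codes we obtain the following result, in which $d$ is not assumed coprime to $q-1$.

**Theorem 3.** *Let $d\equiv1\pmod{p-1}$, and suppose that $\mathcal C_d$ has dimension $2n$ and at most three nonzero weights. Write $n=2^sm$ with $m$ odd.*

*(a) We have $\gcd(d,q-1)=1$.*

*(b) The exponent $d$ is degenerate over the subfield of order $p^{2^s}$. In particular, $m>1$.*

*(c) Let $V$ be the number of solutions of $x^d+(1-x)^d=1$ in $F$. Suppose that $V\le\sqrt{pq}$, as is the case whenever $d\le\sqrt{pq}$. Then $V=p^e$ for some $e$, and the nonzero weights are*

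$$(p-1)p^{n-1}\quad\text{and}\quad(p-1)\bigl(p^{n-1}\pm p^{(n+e)/2-1}\bigr).$$

For example, if the equation in (c) has no solutions outside $\mathbb F_p$, then $n$ is odd and the weights must be those of [4, Table II]. (For $p=2$, compare McGuire [11].) The congruence on $d$ is needed in (a), since the ternary three-weight codes of [4, Section IV] have even $d$.

The key new ingredient is Lemma 4. Sections 3.2 and 3.3, and the last paragraph of Section 3.4, adapt arguments of Feng [5] and Katz [9] from power maps to arbitrary cones. The subfield argument in Section 4 is due to Aubry, Katz and Langevin [1], following Charpin [3] for $p=2$. We include full proofs of these steps.

## 2. A centroid lemma

**Lemma 4.** *Let $D$ be a cone in a finite $\mathbb F_p$-vector space, with $p\mid |D|$. Suppose that an integer $\mu$ satisfies*

$$N(h)\equiv\mu\pmod p\qquad\text{for every nonzero }h\in D+D.$$

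*Then $p\mid\mu$.*

*Proof.* Fix a nonzero $g\in D$. If $p=2$, the involution $(x,y)\mapsto(y,x)$ shows that $N(g)$ is even. Since $g\in D+D$, it follows that $\mu$ is even.

Now let $p$ be odd, and consider

$$T=\{(x,y,z)\in D^3:x+y+z=g\}.$$

Each $x\in D$ is the first coordinate of exactly $N(g-x)$ triples. For $x=g$ this number is $N(0)=|D|\equiv0\pmod p$. For $x\ne g$ it is congruent to $\mu$, because $g-x$ is a nonzero element of $D+D$. Hence

$$|T|\equiv\mu(|D|-1)\equiv-\mu\pmod p.$$

Since $D=-D$ and $p$ is odd, the elements of $D$ sum to zero. The sum of the first coordinates of the triples in $T$ is therefore the vector

$$\sigma=\sum_{x\in D}N(g-x)\,x=\mu\sum_{x\in D\setminus\{g\}}x=-\mu g.$$

The set $T$ is invariant under permutations of the coordinates, so the second coordinates also sum to $\sigma$, as do the third. Summing $x+y+z=g$ over $T$ gives $3\sigma=|T|\,g$, that is,

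$$-3\mu g=-\mu g.$$

Thus $2\mu g=0$. As $p$ is odd and $g\ne0$, we conclude that $p\mid\mu$. ∎

## 3. Proof of Theorem 2

For $f:G\to\mathbb C$, write $\widehat f(\phi)=\sum_g f(g)\phi(g)$. Then $N=1_D*1_D$ and $\widehat N=\widehat D^{\,2}$.

### 3.1. Signs and sizes

**Lemma 5.** *Let $D$ be any cone of size $q$ in a space $G$ of order $q^2$.*

*(i) For nontrivial $\phi$, the sum $\widehat D(\phi)$ is an integer divisible by $p$, and*

$$-q/(p-1)<\widehat D(\phi)\le q.$$

*(ii) If $D$ is not a subspace, then $\widehat D$ takes a negative value and a value strictly between $0$ and $q$.*

*Proof.* (i) Multiplication by $\mathbb F_p^*$ permutes the $p-1$ nonzero cosets of $\ker\phi$ transitively. Each of them therefore contains the same number $w$ of points of $D$. So $\widehat D(\phi)=q-(p-1)w-w=q-pw$, where $0\le(p-1)w<q$.

(ii) Fourier inversion at $0$ gives $\sum_\phi\widehat D(\phi)=q^2$ and $\sum_\phi\widehat D(\phi)^2=q^2N(0)=q^3$. Hence

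$$\sum_\phi\widehat D(\phi)\bigl(q-\widehat D(\phi)\bigr)=0.$$

If every term vanished, we would have $N=q\,1_D$, and $D$ would be closed under addition. So there is both a negative term and a positive term. Since $\widehat D\le q$, this proves (ii). ∎

From now on, assume the hypotheses of Theorem 2. By Lemma 5 there are exactly two nonzero values $A,B$. Both are divisible by $p$, and

$$-q/(p-1)<B<0<A<q.\tag{2}$$

Write $A=p^i\alpha$ and $B=-p^j\beta$, with $\alpha,\beta$ positive and prime to $p$. Let $\gamma$ be the prime-to-$p$ part of $A-B$, and put

$$t=\min(i,j),\qquad \mu=-AB/q>0,\qquad R=N-(A+B)1_D.$$

### 3.2. Divisibility away from $p$

Since $\sum_gN(g)=q^2=|G|$ and $N(0)=q>1$, there is a $g_0$ with $N(g_0)=0$. Moreover $g_0\notin D$, because $0\in D$.

Suppose that $f:G\to\mathbb Z$ satisfies $f(g_0)=0$, and that $\widehat f(\phi)\in\{0,M\}$ for all nontrivial $\phi$, where $M$ is a nonzero integer. Fourier inversion gives

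$$q^2f(g)=q^2\bigl(f(g)-f(g_0)\bigr)=M\sum_{\phi\ne1,\ \widehat f(\phi)=M}\bigl(\overline{\phi(g)}-\overline{\phi(g_0)}\bigr).$$

Thus $q^2f(g)/M$ is both rational and an algebraic integer. So the prime-to-$p$ part of $M$ divides $f(g)$.

Apply this to the functions $N-B1_D$, $N-A1_D$ and $R$. The corresponding values of $M$ are $A(A-B)$, $B(B-A)$ and $-AB$. Taking $g=0$ gives

$$\alpha\gamma\mid q-B,\qquad\beta\gamma\mid q-A,\qquad\alpha\beta\mid q-A-B.\tag{3}$$

A prime dividing two of $\alpha,\beta,\gamma$ divides both $A$ and $B$. By (3) it then divides $q$, which is impossible. So $\alpha,\beta,\gamma$ are pairwise coprime. Taking $g\notin D$ now gives

$$\alpha\beta\gamma\mid N(g)\qquad(g\notin D).\tag{4}$$

### 3.3. A quadratic identity

For nontrivial $\phi$ we have $\widehat R(\phi)\widehat D(\phi)=-AB\,\widehat D(\phi)=q\mu\,\widehat D(\phi)$. Hence $R*1_D-q\mu1_D$ is a constant function. Summing over $G$ determines the constant:

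$$\sum_{x\in D}R(g-x)=q\mu\,1_D(g)+q-A-B-\mu\qquad(g\in G).\tag{5}$$

Taking $g\notin D$ shows that $\mu$ is an integer. Therefore

$$\mu=\alpha\beta p^k,\qquad k=i+j-n\ge0.\tag{6}$$

For $g\in D$, remove the term $R(0)=q-A-B$ from (5) to obtain

$$\sum_{x\in D\setminus\{g\}}\bigl(R(g-x)-\mu\bigr)=0.\tag{7}$$

The case $g=0$ says that $R$ has average $\mu$ on $D\setminus\{0\}$. Equivalently,

$$V=A+B+\mu.\tag{8}$$

Each $h\in G$ has $N(h)$ representations as $g-x$ with $g,x\in D$. Summing (7) over $g\in D$ therefore gives

$$\sum_{h\ne0}N(h)\bigl(R(h)-\mu\bigr)=0.$$

Outside $D$ we have $R=N$. On $D\setminus\{0\}$ we have $R-\mu=N-V$, and this function has sum zero there. Consequently,

$$\sum_{h\in D\setminus\{0\}}\bigl(N(h)-V\bigr)^2+\sum_{h\notin D}N(h)\bigl(N(h)-\mu\bigr)=0.\tag{9}$$

### 3.4. Proof of (a)

We first show that $k\ge1$. Suppose that $k=0$, so that $\mu=\alpha\beta$ is prime to $p$. By (4), $N(h)$ is a nonnegative multiple of $\mu$ for every $h\notin D$. All terms in (9) are then nonnegative, so they all vanish:

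$$N(h)=V\quad(h\in D\setminus\{0\}),\qquad N(h)\in\{0,\mu\}\quad(h\notin D).$$

Since $p$ divides $A$ and $B$, equation (8) gives $V\equiv\mu\pmod p$. Thus $N(h)\equiv\mu\pmod p$ for every nonzero $h\in D+D$. Lemma 4 gives $p\mid\mu$, a contradiction. Hence $k\ge1$.

If $i=j$, then $2t=n+k>n$, as required.

Suppose that $i\ne j$. As $D$ is not closed under addition, some $h\notin D$ has $N(h)>0$. By (9), at least one such $h$ has $N(h)\le\mu$. Then (4) and (6) give $\gamma\le p^k$. On the other hand, $v_p(A-B)=t$, so

$$\gamma=(A+|B|)/p^t>p^{|i-j|}.$$

Therefore $|i-j|<k=i+j-n$, which again says that $2t>n$. ∎

### 3.5. Proof of (b)

Write $A=p^tA_1$, $B=-p^tB_1$ and $q=p^tq_1$. By (2), we have $0<A_1,B_1<q_1$, and in particular $p\mid q_1$. At least one of $A_1,B_1$ is prime to $p$.

Suppose that $\delta=B_1-A_1\ge1$. Since $V>0$, equation (8) gives

$$A_1B_1>\delta q_1\ge q_1.\tag{10}$$

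*Case 1: $p\nmid A_1+B_1$.* Here $\gamma=A_1+B_1$.

If $p\nmid B_1$, then $\beta=B_1$, and (3) gives $A_1B_1<\beta\gamma\le q_1-A_1$. This contradicts (10).

If $p\mid B_1$, then $\alpha=A_1$. Both $p$ and $\alpha\gamma$ divide $q_1+B_1$, so

$$2A_1B_1<p\alpha\gamma\le q_1+B_1<2q_1.$$

This also contradicts (10).

*Case 2: $p\mid A_1+B_1$.* Here $\alpha=A_1$ and $\beta=B_1$. By (3) and (10),

$$\delta q_1<\alpha\beta\le q_1+\delta.$$

As $q_1\ge2$, this forces $\delta=1$ and $\alpha\beta=q_1+1$. Hence $(\alpha+\beta)^2=4q_1+5$. The left side is divisible by $p^2$, and $q_1>1$ is a power of $p$. It follows that $p=q_1=5$. Then $(\alpha,\beta)=(2,3)$, so $B=-3q/5<-q/4$, contrary to (2).

Thus $A\ge|B|$. ∎

### 3.6. Proof of (c)

By (b), (8), the hypothesis on $V$, and (a),

$$0\le A+B<V\le\sqrt{pq}\le p^t.$$

Since $p^t$ divides $A+B$, we get $A+B=0$. The coprime integers $\alpha$ and $\beta$ are then equal, so both are $1$. Hence $V=\mu=p^k$ and $A^2=q\mu=qV$. ∎

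## 4. Power maps

### Proof of Theorem 3

Let $G=F^2$ and $D=\{(x,x^d):x\in F\}$. Since $d\equiv1\pmod{p-1}$, this is a cone of size $q$. Its character sums are the numbers $W_F(a,b)$. As in Lemma 5(i), the codeword indexed by $(a,b)$ has weight

$$\frac{p-1}{p}\bigl(q-W_F(a,b)\bigr).\tag{11}$$

Because $\mathcal C_d$ has dimension $2n$, nonzero pairs $(a,b)$ give nonzero codewords. So $D$ spans $G$. In particular, $D$ is not a subspace, and $d$ is nondegenerate over $F$.

By (11), the sums $W_F(a,b)$ with $(a,b)\ne(0,0)$ take at most three values. One of these is $W_F(1,0)=0$. So Theorem 2 applies. Since also $W_F(0,0)=q$, we obtain

$$v_p\bigl(W_F(a,b)\bigr)>n/2\qquad\text{for all }a,b\in F.\tag{12}$$

Fix an extension of $v_p$ to the algebraic numbers. For a multiplicative character $\chi$ of $F$, let $\tau_F(\chi)=\sum_{x\ne0}\chi(x)\psi_F(x)$ be its Gauss sum. For nontrivial $\chi$, interchanging the order of summation gives

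$$\sum_{b\ne0}\chi(b)W_F(a,b)=\tau_F(\chi)\sum_{x\ne0}\overline\chi^{\,d}(x)\psi_F(ax).\tag{13}$$

By (12), both sides have valuation greater than $n/2$.

**(a)** If $\gcd(d,q-1)>1$, choose a nontrivial $\chi$ with $\chi^d=1$. For $a=0$, the right side of (13) is $(q-1)\tau_F(\chi)$. Thus $v_p(\tau_F(\chi))>n/2$, and the same holds for $\overline\chi$. This contradicts $\tau_F(\chi)\tau_F(\overline\chi)=\pm q$.

**(b)** Suppose that $d$ is nondegenerate over the subfield of order $p^{2^s}$. It is degenerate over $\mathbb F_p$. So there are subfields $K\subset L\subseteq F$ with $[L:K]=2$ such that $d$ is degenerate over $K$ but not over $L$.

Put $Q=|K|$. Multiplying $d$ by a power of $p$ only permutes the sums $W_F(a,b)$, so we may assume that $d\equiv1\pmod{Q-1}$.

The cone $D_L=\{(x,x^d):x\in L\}$ is then a union of $Q+1$ one-dimensional $K$-subspaces of $L^2$. On each of them, an additive character sums to $0$ or $Q$. Correcting for the repeated origin, we find that

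$$W_L(a,b)\in\{-Q,0,Q,2Q,\dots\}\qquad(a,b\in L).$$

The cone $D_L$ is not a subspace. Otherwise $x\mapsto x^d$ would be a field automorphism of $L$, and $d$ would be degenerate over $L$. So by Lemma 5(ii), applied in $L^2$, some $W_L(a,b)$ equals $-Q$.

By (a), the map $x\mapsto x^d$ permutes $L$, so this pair has $ab\ne0$. Rescaling $x$ gives $W_L(1,b_0)=-Q$ for some $b_0\in L^*$.

The identity (13) also holds over $L$, and $\sum_{b\in L^*}W_L(1,b)=Q^2$. Fourier inversion on $L^*$ therefore gives

$$-Q(Q^2-1)=Q^2+\sum_{\chi\ne1}\overline\chi(b_0)\,\tau_L(\chi)\tau_L(\overline\chi^{\,d}).$$

Hence some nontrivial character $\chi$ of $L^*$ satisfies

$$v_p\bigl(\tau_L(\chi)\tau_L(\overline\chi^{\,d})\bigr)\le v_p(Q)=\tfrac12[L:\mathbb F_p].$$

Let $\rho$ be the composite of $\chi$ with the norm from $F$ to $L$. It is nontrivial, and the Hasse–Davenport relation gives

$$\tau_F(\rho)\tau_F(\overline\rho^{\,d})=\bigl(\tau_L(\chi)\tau_L(\overline\chi^{\,d})\bigr)^{[F:L]}.$$

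This number has valuation at most $n/2$. But it is the right side of (13) for the character $\rho$ and $a=1$, so its valuation exceeds $n/2$. This contradiction proves the first assertion of (b). Since $d$ is nondegenerate over $F$, it follows that $m>1$.

**(c)** For $u\ne0$, the substitution $x\mapsto ux$ shows that $N((u,u^d))$ is the number of solutions of $x^d+(1-x)^d=1$. So the two definitions of $V$ agree, and the weights follow from Theorem 2(c) and (11).

Finally, $d$ is not a power of $p$, so $X^d+(1-X)^d-1$ is a nonzero polynomial over $\mathbb F_p$. Hence $V\le d$, and $d\le\sqrt{pq}$ implies $V\le\sqrt{pq}$. ∎

### Proof of Theorem 1

Suppose that $d$ is three-valued over $F$. Then $d$ is coprime to $q-1$ and nondegenerate. Its $p$-cyclotomic coset modulo $q-1$ therefore has size $n$ and differs from that of $1$. So $\mathcal C_d$ has dimension $2n$.

By Theorem K, we have $d\equiv1\pmod{p-1}$, and the spectrum contains $0$. If $ab\ne0$, rescaling $x$ shows that $W_F(a,b)$ lies in the spectrum. If exactly one of $a,b$ is zero, then $W_F(a,b)=0$. By (11), the code $\mathcal C_d$ has three nonzero weights. Theorem 3(b) now shows that $n$ is not a power of $2$.

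A nondegenerate exponent has at least three spectral values [6, Theorem 4.1], so it has at least four when $n$ is a power of $2$. For every other $n$, the exponents (1) are three-valued. ∎

**Remark.** All known three-valued spectra have the form $\{0,\pm A\}$, and we do not prove that this always holds. Theorem 2 shows that any exception must have $A>|B|$, and that $x^d+(1-x)^d=1$ must then have more than $\sqrt{pq}$ solutions in $F$.

## References

1. Y. Aubry, D. J. Katz and P. Langevin, *Cyclotomy of Weil sums of binomials*, J. Number Theory 154 (2015), 160–178. arXiv:1312.3889.
2. A. R. Calderbank, G. McGuire, B. Poonen and M. Rubinstein, *On a conjecture of Helleseth regarding pairs of binary m-sequences*, IEEE Trans. Inform. Theory 42 (1996), 988–990.
3. P. Charpin, *Cyclic codes with few weights and Niho exponents*, J. Combin. Theory Ser. A 108 (2004), 247–259.
4. C. Ding, Y. Gao and Z. Zhou, *Five families of three-weight ternary cyclic codes and their duals*, IEEE Trans. Inform. Theory 59 (2013), 7940–7946.
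5. T. Feng, *On cyclic codes of length $2^{2^r}-1$ with two zeros whose dual codes have three weights*, Des. Codes Cryptogr. 62 (2012), 253–258.
6. T. Helleseth, *Some results about the cross-correlation function between two maximal linear sequences*, Discrete Math. 16 (1976), 209–232.
7. T. Helleseth and C. Li, *An updated review on cross-correlation of m-sequences*, arXiv:2407.16072 (2024).
8. D. J. Katz, *Weil sums of binomials, three-level cross-correlation, and a conjecture of Helleseth*, J. Combin. Theory Ser. A 119 (2012), 1644–1659.
9. D. J. Katz, *Divisibility of Weil sums of binomials*, Proc. Amer. Math. Soc. 143 (2015), 4623–4632. arXiv:1407.7923.
10. D. J. Katz and P. Langevin, *New open problems related to old conjectures by Helleseth*, Cryptogr. Commun. 8 (2016), 175–189. arXiv:1412.8530.
11. G. McGuire, *On three weights in cyclic codes with two zeros*, Finite Fields Appl. 10 (2004), 97–104.
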